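\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{List Ramsey numbers of stars and list edge-colorings\\
of large complete graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let \(r(H;k)\) and \(r_\ell(H;k)\) denote the \(k\)-color Ramsey number
and list Ramsey number of a graph \(H\). A conjecture of Alon et al.\
asserts that the two numbers agree for every star \(K_{1,n}\). Zhao, Mao,
and Zhou proved this for \(n\ge3\). What remains is the List Edge-Coloring
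Conjecture for complete graphs \(K_N\) of even order, which was known for
\(N\in\{p-1,p+1,2p\}\) with \(p\) an odd prime. In this paper, we prove
that \(\chi'_\ell(K_N)=N-1\) for every sufficiently large even \(N\).
Consequently, the List Edge-Coloring Conjecture holds for all but finitely
many complete graphs, and \(r_\ell(K_{1,n};k)=r(K_{1,n};k)\) for all but
finitely many pairs \((k,n)\).
\end{abstract}

\section{Introduction}
Graphs in this paper are finite and simple. We write \(d_G(v)\) for the
degree of \(v\) in \(G\) and \(e(G)\) for the number of edges of \(G\).
A \(k\)-list assignment \(L\) gives each edge \(e\) a set \(L(e)\) of
\(k\) colors. The list chromatic index \(\chi'_\ell(G)\) is the smallest
\(k\) for which the edges of \(G\) can be properly colored from every
\(k\)-list assignment, and \(\chi'(G)\) is the ordinary chromatic index.

The Ramsey number \(r(H;k)\) is the smallest order of a complete graph
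whose edges cannot be colored with \(k\) colors without creating a
monochromatic \(H\). For stars it has long been known.

\begin{theorem}[Burr and Roberts~\cite{BurrRoberts}]\label{thm:BR}
Let \(k,n\ge1\). Then \(r(K_{1,n};k)=k(n-1)+1\) if \(k\) and \(n\) are both
even, and \(r(K_{1,n};k)=k(n-1)+2\) in all other cases.
\end{theorem}

Alon, Buci\'c, Kalvari, Kuperwasser, and Szab\'o~\cite{AlonEtAl} defined
\(r_\ell(H;k)\) as the smallest order of a complete graph that has a
\(k\)-list assignment from which a monochromatic \(H\) cannot be avoided.
Thus \(r_\ell(H;k)\le r(H;k)\). They expected equality for stars.

\begin{conjecture}[\cite{AlonEtAl}]
\(r_\ell(K_{1,n};k)=r(K_{1,n};k)\) for all positive integers \(k\) and
\(n\).
\end{conjecture}

Partial results are due to Alon et al.~\cite{AlonEtAl} and to Ruotolo and
Song~\cite{RuotoloSong}, and odd \(n\) is covered by a theorem of Hilton,
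Stirling, and Slivnik~\cite{HSS}. Recently, Zhao, Mao, and
Zhou~\cite{ZMZ} disposed of all stars with at least three leaves.

\begin{theorem}[Zhao, Mao, and Zhou~\cite{ZMZ}]\label{thm:ZMZ}
If \(k\ge1\) and \(n\ge3\), then \(r_\ell(K_{1,n};k)=r(K_{1,n};k)\).
\end{theorem}

A coloring avoids \(K_{1,2}\) exactly when it is proper. The case \(n=2\)
is therefore the List Edge-Coloring Conjecture, \(\chi'_\ell=\chi'\), for
complete graphs. Galvin~\cite{Galvin} proved that conjecture for bipartite
graphs, and Kahn~\cite{Kahn} proved it asymptotically. H\"aggkvist and
Janssen~\cite{HJ} showed that \(\chi'_\ell(K_N)\le N\), which is sharp for
odd \(N\ge3\). For even \(N\) the conjectured value is \(N-1\). It was
established by Schauz~\cite{Schauz} for \(N=p+1\), and by
Jafari~\cite{Jafari} for \(N=p-1\) and \(N=2p\), where \(p\) is an odd
prime. Those proofs are algebraic, and the orders they reach have density
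zero. We remove the arithmetic condition.

\begin{theorem}\label{thm:main}
There is an \(N_0\) such that \(\chi'_\ell(K_N)=N-1\) for every even
\(N\ge N_0\).
\end{theorem}

\begin{theorem}\label{thm:ramsey}
There is a \(k_0\) such that \(r_\ell(K_{1,n};k)=r(K_{1,n};k)\) for all
\(k,n\ge1\), except possibly when \(n=2\) and \(k\) is an odd integer less
than \(k_0\).
\end{theorem}

We do not prove the whole conjecture. Finitely many cases are left open,
and our argument gives no useful value of \(N_0\).

The lists that leave no room to spare are close to those of the form
\(L(uv)=S\cup F_u\cup F_v\), where the colors of \(S\) appear everywhere
and those of \(F_v\) appear only at \(v\). Section~3 treats assignments far
from this form, using the semi-random method with reserved colors.
Section~4 treats assignments close to it. There we color a sparse subgraph
and the stars of a few vertices, so that one degree condition at each vertex
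and one global count hold exactly. We then finish with a theorem of
Casselgren and Pham~\cite{CP}.

\section{Edge-coloring lemmas}
We start with four known theorems. The first is the form of Galvin's
theorem that his kernel argument proves.

\begin{theorem}[Galvin~\cite{Galvin}]\label{thm:galvin}
Let each vertex of a bipartite graph linearly order its edges, and let
\(\rk(e)\) be the total number of edges that precede \(e\) at its two ends.
If each edge \(e\) has a list of more than \(\rk(e)\) colors, then the
edges can be properly colored from the lists. In particular,
\(\chi'_\ell(G)=\Delta(G)\) for bipartite \(G\).
\end{theorem}

\begin{theorem}[Erd\H{o}s and Gallai~\cite{EG}]\label{thm:EG}
A graph of order \(N\) with matching number \(j\) has at most
\(\max\{\binom{2j+1}2,\binom j2+j(N-j)\}\) edges.
\end{theorem}

\begin{theorem}[Casselgren and Pham~\cite{CP}]\label{thm:CP}
There is a \(\gamma>0\) with the following property. Let \(4\mid p\), and
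fix a set of \(p-1\) colors. Suppose that some edges of \(K_p\) are
properly precolored, with at most \(\gamma p\) such edges at each vertex
and of each color. Suppose that each other edge forbids at most
\(\gamma p\) colors, and that each color is forbidden on at most
\(\gamma p\) edges at each vertex. Then the precoloring extends to a proper
\((p-1)\)-edge-coloring in which no edge has a color that it forbids.
\end{theorem}

\begin{theorem}[Ehard, Glock, and Joos~\cite{EGJ}]\label{thm:EGJ}
Let \(\gamma=1/900\) and let \(\Delta\) be large. Let \(\mathcal H\) be a
\(3\)-uniform hypergraph with maximum degree at most \(\Delta\), codegrees
at most \(\Delta^{1/2}\), and at most \(\exp(\Delta^{\gamma^2})\) edges.
Given at most \(\exp(\Delta^{\gamma^2})\) nonnegative weight functions
\(\omega\) on \(E(\mathcal H)\), each with
\(\omega(E(\mathcal H))\ge\Delta^{3/2}\max\omega\), there is a matching
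\(M\) with \(\omega(M)=(1\pm\Delta^{-\gamma})\omega(E(\mathcal H))/\Delta\)
for all of them.
\end{theorem}

From now on \(N\) is large and even, \(D=N-1\), \(V=V(K_N)\), and \(L\) is
a \(D\)-list assignment on \(E(K_N)\). A \emph{coloring} is a proper
coloring of some of the edges from their lists. It is \emph{complete} if
every edge is colored. An \emph{incidence} is a pair \((e,c)\) with
\(c\in L(e)\), and a \emph{slot} is a pair \((v,c)\) of a vertex and a
color. The slot is \emph{free} if no edge at \(v\) has color \(c\);
otherwise \(v\) \emph{sees} \(c\). Let \(G_c\) be the graph of edges whose
lists contain \(c\), and put \(p_c(v)=d_{G_c}(v)/D\). Then
\(\sum_cp_c(v)=D\). Given weights on the incidences, the \emph{total} of
an edge \(e\) is the weight of all incidences \((e,c)\), and the
\emph{load} of \((v,c)\) is the weight of all incidences \((vw,c)\).

We write \(a\ll b\) when \(a\) is chosen sufficiently small in terms of
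\(b\). Constants hidden in \(O(\cdot)\) are absolute, and roundings are
omitted where they do not matter. In greedy arguments we often avoid
\emph{overloaded} vertices or colors, meaning those already chosen \(uN\)
times for some \(u\). If at most \(tN^2\) choices are made, then at most
\(tN/u\) objects become overloaded.

Our first lemma applies Theorem~\ref{thm:galvin} after splitting vertices,
as is done in \cite{HSS,ZMZ}. Its second part is the alternating-path
argument of Mendelsohn and Dulmage~\cite{MD}. Call a labeling of the arcs
of an oriented graph \emph{admissible} if arcs with a common tail have
different labels, and so do arcs with a common head.

\begin{lemma}\label{lem:arcs}
Let \(H\) be an oriented graph.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item Let each vertex order its out-arcs and, separately, its in-arcs. Let
\(\rk(e)\) count the arcs preceding \(e\) in the out-order of its tail or
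the in-order of its head. If each arc \(e\) has a list of more than
\(\rk(e)\) labels, then there is an admissible labeling from the lists.
\item Suppose that \(H\) has no directed odd cycle and is admissibly
labeled. Then some set of arcs is properly colored by its labels, contains
every arc whose tail has no in-arc, and makes each vertex see the labels of
all its out-arcs in \(H\).
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), split each vertex into a tail copy and a head copy and apply
Theorem~\ref{thm:galvin}. For (ii), the arcs with a given label form
disjoint directed paths and even cycles. Keep alternate arcs of each,
starting with the first arc in the case of a path.
\end{proof}

We shall give many arcs an integer \emph{level}, with different levels on
arcs having a common tail or a common head. Unless stated otherwise, tails
order arcs by decreasing level and heads by increasing level. If the levels
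of the out-arcs of \(v\) lie in \(\{0,\ldots,d-1\}\), then an out-arc \(e\)
of level \(j\) satisfies
\begin{equation}\label{eq:level}
 \rk(e)\le(d-1-j)+j=d-1.
\end{equation}

\begin{lemma}\label{lem:round}
Let \(x\) be a nonnegative weighting of the incidences with \(x\le2/D\) and
with all totals and loads at most \(1+o(1)\). Consider at most \(N^5\)
functions \(\omega\) from incidences to \(\{0,1,2\}\), each with
\(\sum\omega x\le2N\). There is a coloring, using only incidences of
positive weight, on which each \(\omega\) sums to at least
\(\sum\omega x-o(N)\).
\end{lemma}

\begin{proof}
Keep each incidence \((uv,c)\) independently with probability
\(Dx(uv,c)/2\), and regard it as the triple \(\{uv,(u,c),(v,c)\}\).
Matchings in this hypergraph are colorings, and its codegrees are at most
\(1\). Functions with \(\sum\omega x\le N^{0.9}\) can be ignored. By
Chernoff's bound we may assume that the maximum degree is at most
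\((1+o(1))D/2\), and that each remaining \(\omega\) has sum
\((1+o(1))(D/2)\sum\omega x\) on the triples. Now apply
Theorem~\ref{thm:EGJ}.
\end{proof}

The next lemma extends Theorem~\ref{thm:CP} to nearly complete graphs. The
configurations in its proof are in the spirit of the absorbers used for
graph decompositions; see, for example, \cite{BKLO}.

\begin{lemma}\label{lem:complete}
There is an absolute \(\eta_0>0\) such that the following holds for
\(1/n\ll\delta\ll\alpha,\eta_0\). Let \(G\) be a graph of order \(n\) with
minimum degree at least \((1-\delta)n\). For each color \(c\) in a set
\(\mathcal C\), let \(V_c\subseteq V(G)\) have even size at least
\((1-\delta)n\), and suppose that \(d_G(v)=|\{c:v\in V_c\}|\) for all
\(v\). Let each edge \(e\) forbid a set \(Q(e)\) of at most \(\eta_0n\)
colors. Suppose that each vertex and each color occurs in at most
\(\delta n^2\) pairs \((e,c)\) with \(c\in Q(e)\), and that \(c\) is
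allowed on at least \(\alpha n\) edges at each \(v\in V_c\). Then \(E(G)\)
splits into perfect matchings of the sets \(V_c\), the matching of \(V_c\)
using only edges that allow \(c\).
\end{lemma}

\begin{proof}
Whenever we give an edge \(uv\) an allowed color \(c\) with
\(u,v\in V_c\), we delete the edge from \(G\) and delete \(u,v\) from
\(V_c\). This preserves the degree and parity conditions.

Call \((v,c)\) poor if \(v\in V_c\) and \(c\) is forbidden on more than
\(\eta_0n\) edges at \(v\). Each vertex and each color lies in at most
\(2\delta n/\eta_0\) poor pairs. For each poor \((v,c)\), greedily give
color \(c\) to an edge \(vw\) such that \((w,c)\) is not poor and \(w\) is
not overloaded. This colors at most \(\eta_0n\) edges at each vertex and of
each color.

Counting degrees gives \(|\mathcal C|=(1\pm O(\eta_0))n\). Let \(p\) be the
largest multiple of \(4\) not exceeding \(\min\{n,|\mathcal C|+1\}\).
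Remove \(n-p\) vertices in turn by coloring all their edges. Hall's theorem
allows this, since the bipartite graph between the edges and the colors
remaining at a vertex is balanced, and each of its vertices has
\(O(\eta_0)n\) nonneighbors on the other side. Next remove
\(|\mathcal C|-p+1\) colors, using Dirac's theorem to find an allowed
perfect matching of each corresponding \(V_c\). We now have \(p\) vertices
and \(p-1\) colors. Call \((v,c)\) a \emph{hole} if \(v\notin V_c\). The
number of holes at a vertex equals the number of nonedges at it and is
\(O(\eta_0)p\). The number of holes of a color is even and is
\(O(\eta_0)p\).

We construct a set \(E'\subseteq E(G)\), a proper \emph{real} coloring of
\(E'\) by allowed colors, and a proper \emph{auxiliary} coloring of \(E'\)
together with all nonedges. The auxiliary class of \(c\) will be covering
exactly the holes of \(c\) and the vertices covered by the real class of
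\(c\), and the latter vertices will lie in \(V_c\).

At each vertex pair the nonedges with the holes, and within each color pair
up the holes. This yields closed sequences \(v_1,\ldots,v_{2k}\) in which
\(v_iv_{i+1}\) is a nonedge for odd \(i\), while \((v_i,c_i)\) and
\((v_{i+1},c_i)\) are paired holes for even \(i\). If \(k=1\), give
\(v_1v_2\) the auxiliary color \(c_2\). Otherwise choose vertices
\(z_1,\ldots,z_{2k}\) and form the following quadrilaterals, each with a
color of its own.
\begin{itemize}[nosep]
\item For odd \(i\), the quadrilateral \(v_iv_{i+1}z_{i+1}z_i\). Its color
is real on \(v_iz_i\) and \(v_{i+1}z_{i+1}\), and auxiliary on
\(v_iv_{i+1}\) and \(z_iz_{i+1}\).
\item For even \(i\), the quadrilateral \(v_iv_{i+1}z_{i+1}z_i\), with
color \(c_i\). This color is auxiliary on \(v_iz_i\) and
\(v_{i+1}z_{i+1}\), and real on \(z_iz_{i+1}\). The pair \(v_iv_{i+1}\) is
not used.
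\item For \(1\le i<k\), the quadrilateral
\(z_iz_{i+1}z_{2k-i}z_{2k+1-i}\). For odd \(i\) its color is real on
\(z_iz_{i+1}\) and \(z_{2k-i}z_{2k+1-i}\), and auxiliary on the other two
sides. For even \(i\) the roles are exchanged.
\end{itemize}
Every edge meeting some \(z_i\) gets one real and one auxiliary color. In
each quadrilateral the two colorings cover the same vertices, apart from
the two holes in the second kind.

Choose the \(z_i\), and then the unprescribed colors, greedily. We require
that the edges meeting the \(z_i\) be new edges of \(G\), that real colors
be allowed, and that each quadrilateral have four distinct vertices. We
also require that each vertex of a quadrilateral of color \(c\), other than
its two holes, lie in \(V_c\) and in no other quadrilateral of color \(c\).
There are \(O(\eta_0)p^2\) choices in all, and we never choose a vertex or
color more than \(\sqrt{\eta_0}\,p\) times. Each choice is subject to a
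bounded number of conditions, each excluding \(O(\sqrt{\eta_0})p\) options.
So the construction succeeds when \(\eta_0\) is small.

Forbidding \(c\) at a hole \((v,c)\) has no effect, so we drop these
restrictions. Theorem~\ref{thm:CP} extends the auxiliary coloring to all of
\(K_p\), with allowed colors on \(E(G)\setminus E'\). These colors and the
real colors on \(E'\) give the required matchings.
\end{proof}

\section{Unstructured list assignments}
Call \(L\) \emph{\(\varepsilon\)-structured} if there are a set \(S^*\) and
sets \(F^*_v\), \(v\in V\), disjoint from \(S^*\), such that no color lies
in more than \(\varepsilon N\) of the \(F_v^*\) and
\begin{equation}\label{eq:structured}
 \sum_{uv}\bigl\|\one_{L(uv)}-\one_{S^*}-\one_{F_u^*}-\one_{F_v^*}
 \bigr\|_1\le\varepsilon N^3.
\end{equation}
Here \(\one\) denotes the indicator function of a set of colors. We first
show that every other assignment has a fractional coloring with room at
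many vertices.

\begin{lemma}\label{lem:slack}
Let \(1/N\ll\eta\ll\theta\ll\varepsilon\), and suppose that \(L\) is not
\(\varepsilon\)-structured. Put \(Z_v=\{c:p_c(v)\ge1-\theta\}\), and call
\(v\) \emph{quiet} if at most \(\theta N^2\) incidences \((vw,c)\) have
\(c\notin Z_v\). There are weights \((1\pm\theta)/D\) on the incidences,
with all totals equal to \(1\), and a set \(Y\) of at least \(\eta N\)
nonquiet vertices, such that the load of \((v,c)\) is
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item at most \(\max\{p_c(v),1-\theta/2\}\) in all cases;
\item equal to \(p_c(v)\) if \(v\) is quiet;
\item at most \(1-\eta\) if \(v\in Y\).
\end{enumerate}
\end{lemma}

\begin{proof}
Choose \(\theta\ll\kappa\ll\gamma\ll\varepsilon\). Note that
\(|Z_v|\le2N\), and put \(T_c=\{v:c\in Z_v\}\). A \emph{simple move} is an
incidence \((uv,c)\) with \(c\notin Z_u\cup Z_v\); it adds one unit of
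weight to that incidence. A \emph{compound move} consists of distinct
vertices \(u,v,w,w'\) and colors
\[
 c\in(Z_u\cap Z_v)\setminus(Z_w\cup Z_{w'}),\qquad
 c'\in Z_v\setminus Z_u,
\]
with \(c\in L(uw)\) and \(c,c'\in L(uv)\cap L(vw')\). It adds one unit to
\((uw,c)\), \((vw',c)\), and \((uv,c')\), and removes one unit from
\((uv,c)\) and \((vw',c')\). It raises the total of \(uw\) and changes no
other total, and it changes no load at \(v\). No move raises the load of a
slot \((z,a)\) with \(a\in Z_z\).

We claim that there are \(\kappa N^3\) simple moves or \(\kappa N^6\)
compound moves. Suppose not, and put
\(b(uv)=|L(uv)\mathbin\triangle(Z_u\cup Z_v)|\). Then
\(\sum b(uv)\le2\kappa N^3\). Call \(c\) intermediate if
\(\gamma N\le|T_c|\le(1-\gamma)N\).

Assume first that the sets \(T_c\) of intermediate colors have total size
greater than \(\gamma N^2\). Then at least \(\gamma N/8\) vertices \(u\)
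have \(\gamma N/2\) intermediate colors in \(Z_u\) and satisfy
\(\sum_vb(uv)\le\sqrt\kappa N^2\). Fix such a \(u\). Since
\(|Z_w\setminus Z_u|\le D-|Z_u|+b(uw)\), we have
\[
 D-b(ww')\le|Z_w\cup Z_{w'}|
 \le2D-|Z_u|-|Z_u\setminus(Z_w\cup Z_{w'})|+b(uw)+b(uw').
\]
Averaging over \(w,w'\) gives \(D-|Z_u|\ge\gamma^3N/3\). So for all but
\(\kappa^{1/4}N\) vertices \(v\), the list \(L(uv)\) contains
\(\gamma^3N/4\) colors of \(Z_v\setminus Z_u\). Now choose in turn \(u\),
an intermediate \(c\in Z_u\), such a \(v\in T_c\), a color \(c'\), and
\(w,w'\notin T_c\). Each required list membership excludes at most
\(\theta N\) vertices. We obtain at least \(\gamma^8N^6/512\) compound
moves, a contradiction.

Hence that total size is at most \(\gamma N^2\). Put
\(S^*=\{c:|T_c|>(1-\gamma)N\}\) and \(F_v^*=\{c\in Z_v:|T_c|<\gamma N\}\).
As \(\sum_c|T_c|\le2N^2\), the left side of \eqref{eq:structured} is
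\(O(\gamma)N^3\). This contradiction proves the claim.

Use only moves of a type that is abundant. Discard the simple moves with a
quiet end and the compound moves in which \(u\), \(w\), or \(w'\) is quiet.
An incidence plays a given role in at most \(N^3\) compound moves, so at
most \(\theta N^3\) simple or \(3\theta N^6\) compound moves are discarded.
Let \(\xi=\theta/20\). Start with all weights equal to \(1/D\), and perform
every remaining move, with unit \(\xi/D\) for simple moves and
\(\xi/(DN^3)\) for compound moves. Each weight changes by at most
\(5\xi/D\). The total of \(e\) becomes \(1+s(e)\), where
\(0\le s(e)\le2\xi\) and \(\sum s(e)\ge\kappa\xi N^2/2\). Divide the
weights on \(e\) by \(1+s(e)\). Then (i) and (ii) hold.

Let \(Y=\{v:\sum_us(uv)\ge\kappa\xi N/2\}\). Then \(|Y|\ge\kappa N/4\), and
no vertex of \(Y\) is quiet. If \(v\in Y\) and \(c\in Z_v\), then \(c\) is
missing from at most \(\theta N\) lists at \(v\), so the division lowers
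the load of \((v,c)\) by at least \(\kappa\xi/5\). The other loads at \(v\)
are at most \(1-\theta/2\). This proves (iii).
\end{proof}

\begin{lemma}\label{lem:unstructured}
For every \(\varepsilon>0\) and all large even \(N\), if \(L\) is not
\(\varepsilon\)-structured, then it has a complete coloring.
\end{lemma}

\begin{proof}
Take the weights from Lemma~\ref{lem:slack}, and shrink \(Y\) to a set of
even size \(\eta N\). Let \(1/N\ll\delta_0\ll\zeta\ll\sigma\ll\eta\). Call
\(c\) \emph{sure} at \(v\) if \(p_c(v)\ge1-\sigma\), and let \(d_v\) be
\(D\) minus the number of colors sure at \(v\). Every list at \(v\) has at
least \(d_v\) colors that are not sure at \(v\). By the pigeonhole
principle, there is a \(\delta=\delta_0\zeta^i\), with
\(0\le i\le1/\zeta\), such that at most \(\zeta N\) vertices satisfy
\(\zeta\delta N<d_v\le\delta N\). Call these vertices marginal. Put
\(T=\{v:d_v\le\delta N\}\) and \(\rho=\eta\sigma\delta/20\). The vertices
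of \(T\) are quiet, so \(T\cap Y=\varnothing\).

\step{Step 1: Room outside \(T\).}
For each \(v\notin T\cup Y\) and \(y\in Y\), add \(\sigma/(2D)\) to the
weights of \(\delta N\) colors on \(vy\) that are not sure at \(v\), and
rescale the total of \(vy\) to \(1\). A sure color at \(v\) appears on at
least \(\eta N/2\) of these edges, so its load falls by at least \(4\rho\).
The other loads at \(v\) remain at most \(1-\sigma/2\). All loads are now
at most \(1-4\rho\) outside \(T\) and at most \(1-\eta/2\) on \(Y\). Loads
on \(T\) are unchanged, and all weights lie in \([0.8/D,1.2/D]\).

\step{Step 2: The colors that are not sure.}
Arrange \(V\setminus Y\) in two cyclic sequences \((a_i)\) and \((b_i)\) of
equal length, with the marginal vertices evenly spaced in each. For
\(v\in T\) and \(0\le j<d_v\), draw an arc of level \(j\) from \(v\) to
\(b_{i+j}\) if \(v=a_i\), and to \(a_{i+j+1}\) if \(v=b_i\). These arcs lie
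on distinct edges, there are at most \(2\zeta\delta N^2\) of them, and
in-degrees are at most \(5\zeta\delta N\). Give each arc the colors of its
list that are not sure at its tail. By \eqref{eq:level} and
Lemma~\ref{lem:arcs}, there is a coloring in which every \(v\in T\) sees at
least \(d_v\) colors that are not sure at \(v\). Consequently, in every
extension of this coloring,
\begin{equation}\label{eq:sure}
 \text{a vertex of \(T\) with an uncolored edge has a free sure color.}
\end{equation}

Call a color heavy if at least \(\sigma N\) vertices see it. There are at
most \(4\zeta\delta N/\sigma\) heavy colors. For each heavy \(c\), keep
giving color \(c\) to edges between vertices of \(T\) at which \(c\) is
sure and free, until at most \(2\sigma N\) such vertices remain. Let
\(\varphi_0\) be the resulting coloring. It has no edge meeting \(Y\). Its
degrees are at most \(2\delta N\) on \(T\) and at most \(5\zeta\delta N\)
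elsewhere, and its average degree is at most \(8\zeta\delta N/\sigma\).

\step{Step 3: Coloring almost all edges.}
Set to zero the weight of every incidence that is no longer usable, and
rescale the total of each uncolored edge to \(1\). The factor for \(uv\) is
at most \(1+2(d_{\varphi_0}(u)+d_{\varphi_0}(v))/D\). Thus loads rise by
\(O(\delta)\) on \(T\) and by at most \(\rho\) elsewhere.

Call \(vy\) \emph{flexible} if \(v\in T\), \(y\in Y\), and \(L(vy)\) has at
least \(N/2\) colors sure at \(v\). For each \(v\in T\), all but
\(3\sigma N\) of its edges to \(Y\) are flexible. Multiply the weights on
flexible edges by \(1-\sqrt\delta\). A free sure slot on \(T\) had load at
least \(\eta/2\) on these edges, and the other slots on \(T\) have load at
most \(1-\sigma/2\). So all loads are now at most \(1-3\rho\), and those on
\(Y\) are at most \(1-\eta/3\).

Reserve each slot \((v,c)\) independently with probability \(r_v\), where
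\(r_v=\eta/4\) on \(Y\) and \(r_v=\rho\) elsewhere. Set the weight of
\((uv,c)\) to zero if one of its slots is reserved, and otherwise divide it
by \((1-r_u)(1-r_v)\). This preserves expected weights. With high
probability all totals and loads are at most \(1+o(1)\), and every
uncolored edge has \(\rho^2N/2\) colors in its list that are free and
reserved at both ends. By the bounded differences inequality and
Lemma~\ref{lem:round}, we can extend \(\varphi_0\) to a coloring
\(\varphi_1\), using no further reserved slot, such that:
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item each vertex meets at most \(2\sqrt\delta N\) uncolored flexible edges
and \(o(N)\) other uncolored edges;
\item each color is sure and free at no more than \(4\sigma N\) vertices of
\(T\);
\item if \(vy\) is flexible and \(c\) is sure at \(v\), then there are at
least \(\eta^3N/60\) vertices \(y'\in Y\) such that \(c\in L(vy')\), the
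color \(c'=\varphi_1(vy')\) lies in \(L(vy)\), and both \((y',c)\) and
\((y,c')\) are reserved.
\end{enumerate}
Indeed, (a) follows from the totals. For heavy colors (b) holds by Step~2.
For other colors, each free sure slot on \(T\) had load at least
\(1-3\sigma\) before the reservation. For (c), the incidences \((vy',c')\)
with \(y'\in Y\), \(c\in L(vy')\), and \(c'\in L(vy)\) had weight at least
\(\eta N/3\) before the reservation. Requiring two further slots to be
reserved multiplies the expected weight by \((\eta/4)^2\).

\step{Step 4: The remaining edges.}
Color the remaining nonflexible edges greedily with colors reserved at both
ends, using each color at most \(\delta N\) times. Then treat the uncolored
flexible edges \(vy\) in turn. By \eqref{eq:sure}, \(v\) has a free sure
color \(c\). Choose \(y'\) as in (c), recolor \(vy'\) with \(c\), and give
\(vy\) the color \(c'\). We require that \(vy'\) has not been recolored,
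that \((y',c)\) and \((y,c')\) are still free, and that neither \(y'\) nor
\(c'\) has played its present role \(\delta^{1/4}N\) times. By (a) and (b),
these conditions exclude \(O(\sigma+\delta^{1/4})N\) choices, which is less
than \(\eta^3N/60\). Hence all edges get colored.
\end{proof}

\section{Structured list assignments}
In this section, we prove the following counterpart of
Lemma~\ref{lem:unstructured}.

\begin{lemma}\label{lem:structured}
\textup{(i)} There is an \(\varepsilon>0\) such that, for large even \(N\),
every assignment that is \(\varepsilon\)-structured with all \(F_v^*\)
empty has a complete coloring.

\noindent
\textup{(ii)} For every \(\nu>0\) there is an \(\varepsilon>0\) such that,
for large even \(N\), every assignment that is \(\varepsilon\)-structured
with \(|S^*|\le(1-\nu)N\) has a complete coloring.
\end{lemma}

\begin{proof}
We prove the two parts together, calling them the \emph{flat} case and the
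\emph{split} case. Put \(\nu=1\) in the flat case. Let \(\alpha=1/100\) and
\[
 1/N\ll\varepsilon\ll\varepsilon_1\ll\mu\ll\beta\ll\tau\ll\sigma\ll
 \delta_0\ll\delta\ll\delta_1\ll\delta_2\ll\delta_3\ll\eta\ll\nu,\eta_0,
\]
where \(\eta_0\) comes from Lemma~\ref{lem:complete}. Put \(m=\mu N\) and
\(g=\tau^4N\).

\step{Step 1: Types of colors and vertices.}
A color \(c\) is \emph{core} if \(e(G_c)\ge(1-\beta)\binom N2\),
\emph{small} if \(e(G_c)\le\beta\binom N2\), and \emph{medium} otherwise.
It is \emph{dense} at \(v\) if \(p_c(v)\ge\alpha\). A core color is dense
at all but \(2\beta N\) vertices, and a small color is dense at no more
than \(100\beta N\) vertices. Let \(S\) be the set of core colors. Let
\(S_v\) and \(F_v\) be the sets of core and of small colors dense at \(v\).
Define
\[
 f=\frac{D-|S|}2,\qquad t_v=|S\setminus S_v|,\qquad
 \err(uv)=\|\one_{L(uv)}-\one_S-\one_{F_u}-\one_{F_v}\|_1 .
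\]

Let \(E_c\) be the contribution of \(c\) to \eqref{eq:structured}. At most
\(10\varepsilon N/\beta\) colors have \(E_c\ge\beta N^2/10\). Any other
color is core if it lies in \(S^*\), and small if not. In the latter case
it lies in \(F_v\mathbin\triangle F_v^*\) for only \(O(E_c/N)\) vertices
\(v\). Hence \(\sum\err(uv)=O(\varepsilon/\beta)N^3\), and there are at
most \(\varepsilon_1N\) medium colors.

We have \(\bigl||F_u|+|F_v|-2f\bigr|\le\err(uv)\). Also, for real numbers
\(y_v\) indexed by any set of at least three vertices, the identity
\(2y_u=(y_u+y_v)+(y_u+y_w)-(y_v+y_w)\) shows that
\begin{equation}\label{eq:pairs}
 \text{the mean of \(|y_u|\) is at most \(3/2\) times the mean of
 \(|y_u+y_v|\).}
\end{equation}
It follows that
\begin{equation}\label{eq:small}
 \sum_{uv}\err(uv)\le\varepsilon_1N^3,\qquad
 \sum_vt_v\le\varepsilon_1N^2,\qquad
 \sum_v\bigl||F_v|-f\bigr|\le\varepsilon_1N^2 .
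\end{equation}
Moreover, \(|f|\le\varepsilon_1N\) in the flat case, and \(f\ge\nu N/3\) in
the split case.

Let \(X=\{v:\sum_u\err(uv)>\delta N^2\}\) and \(W=V\setminus X\). Then
\(|X|\le\varepsilon_1N\), and every \(v\in W\) has \(t_v\le2\delta N\) and
\(\bigl||F_v|-f\bigr|\le2\delta N\). Put \(M_v=\sum_u|S\setminus L(uv)|\).

One part of the flat case can be settled at once. Suppose that
\(\sum_{x\in X}M_x\le\delta_3N^2\) and \(\sum_{v\in W}t_v\le\delta_3N\).
Then \(M_v\le\delta_3N^2\) for all \(v\), and there is a set \(S'\) of
\(D-d\) core colors dense at every vertex, where
\(d=\lceil4\delta_3N\rceil\). By Theorem~\ref{thm:galvin}, color a
\(d\)-regular spanning bipartite graph with colors outside \(S'\). At each
vertex, at most \(\delta_3N/\eta\) lists miss more than \(\eta N\) colors
of \(S'\). Color the remaining edges of this kind greedily with colors
outside \(S'\). Start with \(V_c=V\) for \(c\in S'\), and for each greedily
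colored edge delete its two ends from a common \(V_c\) that is not
overloaded. Lemma~\ref{lem:complete}, with \(Q(e)=S'\setminus L(e)\), now
finishes the coloring. So in the flat case we may assume that
\begin{equation}\label{eq:hard}
 \sum_{x\in X}M_x>\delta_3N^2\qquad\text{or}\qquad
 \sum_{v\in W}t_v>\delta_3N .
\end{equation}

\step{Step 2: Irregular incidences.}
For \(v\in W\) put \(z_v=f+t_v-|F_v|\), so that \(|z_v|\le4\delta N\). For
core \(c\) put \(K_c^W=\{v\in W:c\notin S_v\}\). An incidence \((uv,c)\)
with \(u,v\in W\) is \emph{irregular} if \(c\) is small and
\(c\notin F_u\cup F_v\), or if \(c\) is core and \(K_c^W\) equals \(\{u\}\)
or \(\{v\}\). Let \(i(uv)\) and \(h(uv)\) count the irregular incidences
and the medium colors on \(uv\). Let \(l(uv)\) be the number of core colors
with \(u,v\in K_c^W\), plus the number of core colors \(c\in L(uv)\) with
\(|K_c^W|\ge2\) and \(K_c^W\cap\{u,v\}\ne\varnothing\). Counting the \(D\)
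colors of \(L(uv)\) by type gives
\begin{equation}\label{eq:z}
 z_u+z_v\le i(uv)+h(uv)+l(uv).
\end{equation}
On each edge \(uv\) inside \(W\), mark \(\min\{i(uv),(z_u+z_v)^+\}\)
irregular incidences. Let \(I\) be the number of marked incidences. By
\eqref{eq:small}, \(I\le2\varepsilon_1N^3\).

Take a maximal coloring by marked incidences with at most \(\delta_1N/10\)
edges at each vertex and of each color. Each of its edges carries at most
\(8\delta N\) marked incidences and shares a slot with at most
\(2\alpha N\) of them. A vertex at its bound meets at most \(8\delta N^2\)
marked incidences, and a color at its bound has at most \(\beta N^2\).
By maximality the coloring has at least \(I/(3\alpha N)\) edges. Let \(J\)
consist of \(\lceil I/(3\alpha N)\rceil\) of them.

Call \(v\) \emph{typical} if \(v\in W\) and each of \(t_v\),
\(\bigl||F_v|-f\bigr|\), and \(d_J(v)\) is at most \(m/100\). All but
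\(m/100\) vertices of \(V\) are typical.

\step{Step 3: The vertices of \(X\).}
For \(x\in X\) and \(y\in W\), put \(L'(xy)=L(xy)\setminus F_y\). Put
\(q_c(x)=|\{y\in W:c\in L'(xy)\}|/N\) and \(Z_x=\{c:q_c(x)>1-\tau\}\). Call
\(x\) \emph{tight} if
\begin{equation}\label{eq:tight}
 \sum_{c\notin Z_x}q_c(x)\le\tau N\qquad\text{and}\qquad
 \sum_{y\in W}|F_y\setminus L(xy)|\le\tau N^2,
\end{equation}
and \emph{loose} otherwise.

Let \(x\) be tight. Then
\(\sum_{y\in W}\|\one_{L(xy)}-\one_{Z_x}-\one_{F_y}\|_1\le4\tau N^2\), so
\(|Z_x|=D-f\pm5\tau N\). The small colors of \(Z_x\) lie in \(F_x\), and
\(|F_x\setminus Z_x|\le200\tau N\) by \eqref{eq:tight}. Hence
\(\delta N^2<\sum_y\err(xy)\le|S\setminus Z_x|N+O(\tau)N^2\), which gives
\begin{equation}\label{eq:skip}
 |S\setminus Z_x|\ge\delta N/2\qquad\text{and}\qquad
 |Z_x\setminus S|\ge f+\delta N/3 .
\end{equation}

Let \(X'\) be \(X\) in the flat case, and the set of tight vertices in the
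split case. For \(x\in X'\) put \(r_x=\lfloor M_x/(10N)\rfloor\) in the
flat case and \(r_x=\lceil f+\delta_0N\rceil\) in the split case. A typical
\(y\) is \emph{rich for \(x\)} if \(L'(xy)\) has at least
\(r_x+\delta_0N\) noncore colors.

In the split case, \eqref{eq:skip} shows that all but \(\delta_0N\)
vertices are rich for \(x\). In the flat case,
\(\sum_y|L(xy)\setminus S|=M_x+2fD\), and \(|F_x|\) is at most this sum
divided by \(\alpha D\). So \(\sum_y\err(xy)\le102M_x+O(\varepsilon_1)N^2\)
and \(M_x\ge\delta N^2/200\). At least \(4.9r_x\) lists at \(x\) miss
\(5r_x\) or more core colors, so at least \(4r_x\) vertices are rich for
\(x\). In both cases \(r_x\ge f+\delta_0N\) and \(r_x\ge\delta_0N\).

Let \(U_0\) consist of \(\delta_0N/2\) vertices of \(W\) with the smallest
values of \(t_v\). Partition \(W\) at random into \(A\) and \(B\), with
\(|B|-|A|\in\{2|X|,2|X|+1\}\). By the inequalities of Hoeffding and
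Chebyshev, we may assume the following. The set \(B\) contains a third of
\(U_0\), and a third of the vertices rich for each \(x\in X'\). If \(x\)
violates the first condition of \eqref{eq:tight}, then at least
\(\tau N^2/3\) pairs \((y,c)\) have \(y\in A\) and
\(c\in L'(xy)\setminus Z_x\). If the second alternative of \eqref{eq:hard}
holds, then \(\sum_{v\in A}t_v\ge\delta_3N/3\).

Put \(\Gamma=N^{-2}\sum_{uv\subseteq W}|z_u+z_v|\). By \eqref{eq:pairs},
\(\sum_{v\in W}|z_v|\le4\Gamma N\). So at least \(\delta_0N/8\) vertices
\(y\in U_0\cap B\) are typical and have \(|z_y|\le100\Gamma/\delta_0\). Let
\(U\) consist of \(\delta_0N/50\) of them with the smallest degrees in
\(J\). At most half of the edges of \(J\) meet \(U\). Put
\(f^*=\max_{y\in U}|F_y|\), so that \(|f^*-f|\le m/100\).

\step{Step 4: The edges inside \(X\).}
Put \(k_1=4/\delta_0\). If \(|X'|\ge k_1\), color the edges inside \(X\)
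greedily. If \(|X'|<k_1\), we first color the edges inside \(X'\). Each
time such an edge gets a noncore color, we \emph{ban} a core color at both
of its ends, and never use that color at these two vertices.

Call a color fresh if it has been neither used nor banned in this step.
Call \(c\) \emph{negligible at \(x\)} if \(x\) is loose or
\(q_c(x)\le\sigma\). For tight \(x\), all but \(\tau N/\sigma\) colors
outside \(Z_x\) are negligible. By \eqref{eq:skip}, each vertex of \(X'\)
has at least \(\delta N/3\) negligible core colors.

Consider an edge \(xx'\) inside \(X'\). If its list has a fresh core color,
use it. Otherwise its list has at most \(k_1^2\) core colors. If some fresh
core color is negligible at both ends, ban it and give \(xx'\) any fresh
color of its list. If not, then \(x\) is tight, and \(Z_x\) contains at
least \(\delta N/4\) of the core colors negligible at \(x'\). Since
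\(|Z_x|\le D+6\tau N\), the list \(L(xx')\) has at least \(\delta N/5\)
colors outside \(Z_x\). Give \(xx'\) a fresh color negligible at \(x\), and
ban a fresh core color negligible at \(x'\). Finally, color the other edges
inside \(X\) greedily, respecting the bans.

To each ban at a tight \(x\) there corresponds a different negligible color
that is used or banned at \(x\). Such a color lies in \(L(xy)\) for at most
\((\sigma+100\beta)N\) vertices \(y\in W\). Let \(U_x\) be the set of
\(y\in U\) whose list \(L(xy)\) contains none of these colors, and put
\(U_x=U\) for loose \(x\). Then \(|U_x|\ge|U|/2\). Writing \(n_x\) for the
number of uncolored edges at \(x\), we obtain for tight \(x\) and
\(y\in U_x\) that
\begin{equation}\label{eq:critical}
 L(xy)\text{ has at least \(n_x\) colors neither used nor banned at \(x\).}
\end{equation}

\step{Step 5: Arcs from \(B\) to \(A\).}
This step occurs only in the flat case. Put \(d_v=D-|S_v|=2f+t_v\) for
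\(v\in W\). Then \(d_v\le3\delta N\), and \(d_v\le m/50\) for typical
\(v\). All arcs inside \(W\), here and in Step~6, are placed on distinct
edges outside \(J\). An arc \(vw\) inside \(W\) gets the list
\(L(vw)\setminus S_v\), which has size \(d_v+|S_v\setminus L(vw)|\).

If the first alternative of \eqref{eq:hard} holds, put \(A_0=\varnothing\).
Otherwise choose a minimal \(A_0\subseteq A\) with
\(\sum_{v\in A_0}t_v\ge2\delta_2N\). For \(v\in A_0\) put
\(a_v=\lceil t_v/2\rceil\), and call \(y\) good for \(v\) if
\(|S_y\setminus L(yv)|\ge a_v\). Each color of \(S\setminus S_v\) lies in
\(S_y\setminus L(yv)\) for all but \((\alpha+2\beta)N\) vertices \(y\). So
all but \(0.03N\) vertices of \(W\) are good for \(v\). Choose \(a_v\) good
vertices of \(B\) for each \(v\in A_0\), all distinct, and call them
\emph{favored}. From each such \(y\) with \(d_y\ge0\), draw an \emph{extra}
arc to its vertex \(v\).

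For each \(j<m/50\), choose \(|B|-|A|\) vertices of \(B\) to be
\emph{exempt} at level \(j\). There are at most \(3|X|\) of them. We assign
each to some \(x\in X\) for which it is rich, with at most three per level
assigned to any \(x\), and with no pair \((x,y)\) occurring twice. By
Hall's theorem, match the rest of \(B\) perfectly to \(A\), giving each
vertex of \(A_0\) a good partner. Make the matching edge at \(v\in B\) an
arc of level \(j\) with tail \(v\) if \(j<d_v\), and discard it otherwise.
For \(j\ge m/50\), only atypical vertices have \(d_v>j\). Give those in
\(B\) arcs of level \(j\) to distinct vertices of \(A\setminus A_0\),
greedily.

An extra arc comes last at its tail, and at its head it precedes the arcs
with levels. An arc \(yv\) has \(\rk(yv)<d_y\) if \(v\notin A_0\), and
\(\rk(yv)<d_y+a_v\) if \(v\in A_0\). So Lemma~\ref{lem:arcs}(i) gives an
admissible labeling, which we fix. In-degrees are at most \(3\delta N\),
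and at most \(m/20\) at typical vertices.

\step{Step 6: The edges from \(X\) to \(W\), and arcs from \(A\) to \(B\).}
Direct all edges between \(X\) and \(W\) towards \(W\). We first find, for
each loose \(x\), a set \(Y_x\) of \(\tau N/5\) typical vertices, none
assigned to \(x\) as exempt, such that for \(y\in Y_x\) the edge \(xy\) is
uncolored and
\begin{equation}\label{eq:loose}
 L'(xy)\text{ has at least \(n_x-f+g\) colors not used at \(x\).}
\end{equation}
If \(x\) violates the second condition of \eqref{eq:tight}, then at least
\(\tau N/2\) typical \(y\) have \(|F_y\setminus L(xy)|\ge\tau N/2\), and
these suffice. Otherwise, greedily color \(\tau^2N\) edges \(xy\), with
\(y\in A\) typical, by colors of \(L'(xy)\setminus Z_x\). We avoid colors
used or banned at \(x\), colors of \(J\) at \(y\), and labels of arcs
entering \(y\), including the edges just colored from other vertices of
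\(X\). The choice of \(A\) makes this possible, and we update \(n_x\). Each
chosen color is missing from \(L'(xy)\) for at least \(\tau N/2\) typical
\(y\) with \(xy\) uncolored. So at least \(\tau N/4\) such lists miss
\(\tau^3N/4\) or more of the chosen colors, which gives \eqref{eq:loose}.

Put \(P_x=f^*\) for tight \(x\), and \(P_x=\max\{0,\lceil f-g/2\rceil\}\)
for loose \(x\). Thus \(P_x=0\) for loose \(x\) in the flat case. We put
the uncolored edges at \(x\) in positions \(0,\ldots,n_x-1\), with higher
positions preceding lower ones, as follows.
\begin{itemize}[nosep]
\item For \(j<\min\{m,P_x\}\), the edge in position \(j\) goes to \(U_x\)
and has level \(j\).
\item If \(x\) is tight and \(j<m\), the edge in position \(P_x+j\) goes to
\(U_x\) and has level \(j\).
\item If \(x\) is loose, the edges to \(Y_x\) fill the \(\tau N/5\)
positions starting at \(P_x\).
\item The edges to atypical vertices have the highest positions.
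\item If \(x\in X'\), the next \(r_x\) highest positions hold edges to rich
vertices, called \emph{rich edges}. In the flat case they go to \(B\) and
include the edges to all exempt vertices assigned to \(x\).
\end{itemize}
The other edges fill the other positions. These ranges of positions are
disjoint; in the split case this uses \(2f\le D-\delta N/2\) when some
vertex is tight. Since \(|U_x|\ge\delta_0N/100\), we can choose the edges
with levels greedily, avoiding \(Y_x\) and the exempt vertices of \(x\), so
that edges of equal level have different heads. Enough rich vertices then
remain. Vertices of \(X\) order their arcs by position and not by level.

In the flat case we also give each \(v\in A\) one arc to \(B\) of each
level \(j<d_v\). At level \(j\), at most \(2|X|\) heads are taken by \(X\).
For \(j<m/50\), Hall's theorem matches \(A\) into the rest of \(B\). For
larger \(j\) there are only atypical tails, and we proceed greedily.

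Each head orders the arcs of this step by level, with arcs having no level
last. It has at most \(m/20\) such in-arcs. The list of an arc \(xy\) with
\(x\in X\) is formed as follows. Take \(L(xy)\) if its position is below
\(P_x\), and \(L'(xy)\) otherwise. Delete the colors used or banned at
\(x\). If the arc has no level, also delete the colors of \(J\) at \(y\)
and the labels already given to arcs entering \(y\). If it is rich, delete
in addition all core colors and the labels of the arcs of Step~5 leaving
\(y\). For typical \(y\), the deletions made on account of \(y\) or of bans
remove at most \(m/5\) colors.

We check that every list is longer than the rank of its arc. For tails in
\(A\) this is \eqref{eq:level}. An arc at position \(j\) is preceded at
\(x\) by \(n_x-1-j\) arcs.
\begin{itemize}[nosep]
\item An arc with a level and with \(j<P_x\) has rank at most \(n_x-1\).
Its list has at least \(n_x\) colors, by \eqref{eq:critical} or because a
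loose \(x\) with \(P_x>0\) has no bans.
\item An arc with a level and with \(j\ge P_x\) has rank at most
\(n_x-1-f^*\). By \eqref{eq:critical}, its list has at least \(n_x-f^*\)
colors.
\item An arc to an atypical vertex has rank at most \(m\) and at least
\(N/3\) colors.
\item A rich edge has rank at most \(r_x+m\) and at least
\(r_x+\delta_0N/2\) colors.
\item Any other arc has rank at most \(n_x-j+m/20\). If \(j<P_x\), then
\(j\ge m\) and the list has at least \(n_x-m/5\) colors. If \(y\in Y_x\),
then \(j\ge f-g/2\) and the list has at least \(n_x-f+g-m/5\) colors. In
the remaining case \(j\ge f+0.9m\) and the list has at least \(n_x-f-m/4\)
colors.
\end{itemize}
So Lemma~\ref{lem:arcs}(i) applies. The labels from Steps~5 and~6 together
are admissible, because the arcs of Step~6 entering \(A\) have no level.
Directed cycles alternate between \(A\) and \(B\).
Lemma~\ref{lem:arcs}(ii) and Step~4 therefore give a coloring
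\(\varphi_0\) that contains every edge meeting \(X\), and in which each
vertex of \(W\) sees the labels of all its out-arcs.

\step{Step 7: Enlarging the color classes.}
Let \(J'\) be the set of edges of \(J\) that do not conflict with an edge
meeting \(X\). Conflicts occur only on \(U\), so \(|J'|\ge|J|/2\). We build
a second coloring \(\varphi_1\). It starts with \(J'\) and the edges
meeting \(X\), and is extended on edges not used by \(\varphi_0\).

First consider the free slots \((v,c)\) with \(v\in W\) and \(c\in F_v\).
In the split case consider only those with \(p_c(v)<1-\eta\). There are
\(O(\delta/\eta)N\) of them at each vertex and
\(O(\varepsilon_1/\eta)N^2\) in all. For each, greedily give color \(c\) to
an edge from \(v\) to a vertex of \(W\) that is not overloaded and at which
\(c\) is not dense.

Next, for each medium \(c\), add a matching of color \(c\) inside \(W\)
with at least \(e(G_c)/D+\beta^2N/20\) edges. To see that it exists, write
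\(e(G_c)=y\binom N2\), where \(\beta\le y\le1-\beta\). By
Theorem~\ref{thm:EG}, a graph with no such matching has at most
\(e(G_c)-\beta^2N^2/20\) edges. But only \(O(\varepsilon_1/\eta)N^2\) edges
of \(G_c\) are unavailable.

For each color, start with its class in \(\varphi_0\) and switch along
every path of the symmetric difference with its class in \(\varphi_1\) that
has more edges from \(\varphi_1\). The new class covers all vertices that
were covered in \(\varphi_0\), and is at least as large as the class in
\(\varphi_1\). Since \(\varphi_0\) and \(\varphi_1\) share no edge inside
\(W\), the new classes form a coloring.

Finally, color each uncolored edge \(uv\) with \(\err(uv)>\eta N\). There
are at most \(\delta N/\eta\) such edges at each vertex of \(W\). Since
\(|S|+|F_u|+|F_v|=D\pm4\delta N\), the list of \(uv\) has at least
\(\eta N/4\) small colors outside \(F_u\cup F_v\). Use these greedily,
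avoiding overloaded colors. Call the final coloring \(\varphi\). Its
degrees on \(W\) are at most \(\delta_1N\). In the split case each small
color is used on at most \(\delta_1N\) edges.

For \(c\in S\), let \(V_c\) be the set of \(v\in W\) at which \(c\) is
dense and free. A core color on an edge inside \(W\) is not dense at one of
its ends, so \(|W\setminus V_c|\le5\beta N\). For \(v\in W\), let \(k_v=0\)
in the flat case, and let \(k_v\) be the number of free colors of \(F_v\)
in the split case.

\step{Step 8: The global count.}
We claim that
\begin{equation}\label{eq:count}
 \Pi:=e(\varphi)+\sum_{c\in S}\Bigl\lfloor\frac{|V_c|}2\Bigr\rfloor
 +\sum_{v\in W}k_v\ge\binom N2 .
\end{equation}
For \(x\in X\), redefine \(S_x\) to be the set of core colors seen by
\(x\), and put \(t_x=|S\setminus S_x|\). Let \(\pi_x\le P_x\) count the
edges \(xy\) with \(y\in W\) and color in \(F_y\), and put
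\(h_x=f-\pi_x\). For core \(c\) put \(K_c=\{v\in V:c\notin S_v\}\), and
obtain \(K_c'\) by removing the two vertices at which \(c\) is banned, if
any. Put \(b=\sum_{c\in S}\lfloor|K_c'|/2\rfloor\). Let \(R_0\) be the
number of banned colors, and \(R\) the number of edges inside \(X\) with
noncore colors.

Let \(c\) be core, and let \(j_c\in\{0,1\}\) be its number of edges in
\(J'\). If \(j_c=1\), then the single vertex of \(K_c^W\) sees \(c\) in
\(\varphi\), because it is an end of every edge of color \(c\) inside
\(W\). Write \(R_c=1\) if \(c\) is banned and \(R_c=0\) if not. Since \(N\)
is even, \(c\) contributes to \(\Pi\) at least
\[
 \Bigl\lfloor\frac{N-|K_c|+j_c}2\Bigr\rfloor
 =\frac N2-|K_c|+R_c+\Bigl\lfloor\frac{|K_c'|+j_c}2\Bigr\rfloor
 \ge\frac N2-|K_c|+R_c+\frac{\lfloor|K_c'|/2\rfloor+j_c}2 .
\]
Put \(H=\sum_{c\text{ medium}}(e(G_c)/D+\beta^2N/20)\). By comparison with
\(\varphi_1\), the noncore colors contribute at least
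\[
 \sum_{v\in W}|F_v|+\sum_{x\in X}(D-|S_x|-\pi_x)-R+H
\]
plus the number of small-colored edges in \(J'\). Adding these bounds gives
\begin{equation}\label{eq:sum}
 \Pi-\binom N2\ge\Bigl(\frac b4+\frac{|J|}4+H-\sum_{v\in W}z_v\Bigr)
 +\Bigl(\frac b4+\sum_{x\in X}h_x+R_0-R\Bigr).
\end{equation}

Let \(\Gamma^+\) and \(\Gamma^-\) be the sums of the positive and of the
negative parts of \(z_u+z_v\) over the edges inside \(W\). Then
\(\Gamma^++\Gamma^-=\Gamma N^2\) and
\(\Gamma^+-\Gamma^-=(|W|-1)\sum z_v\). A core color with \(k=|K_c^W|\ge2\)
contributes at most \(k^2/2+\alpha Nk\le6\alpha N\lfloor k/2\rfloor\) to
\(\sum l(uv)\). So \eqref{eq:z} gives
\[
 \Gamma^+\le I+\sum_{c\text{ medium}}e(G_c)+6\alpha Nb .
\]
Here \(|J|/4\ge8I/N\) and \(H\ge(1+\beta^2/10)\sum e(G_c)/D\). Hence
\(b/4+|J|/4+H\ge(1+\beta^2/20)\Gamma^+/(|W|-1)\), and the first bracket of
\eqref{eq:sum} is at least \(\beta^2\Gamma N/20\). This proves
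\eqref{eq:count} if \(X\) is empty, so assume that it is not.

For \(x\in X'\), the rich edges have noncore colors from \(L'\). Therefore
\begin{equation}\label{eq:rich}
 t_x+h_x=(D-|S_x|-\pi_x)-f\ge r_x-f\ge\delta_0N .
\end{equation}
We also have \(2b\ge\sum_{v\in V}t_v-2R_0-|S|\). In the flat case
\eqref{eq:rich} gives \(t_x\ge\delta_0N-f\), and in the split case
\(|S|\le(1-\nu/2)N\). In both cases
\(\sum_{v\in W}t_v\le(1-0.9\delta_0)N+2b\). If \(b\le\delta_0N/10\), it
follows that \(t_y=0\) on \(U_0\). Otherwise \(\sum_{v\in W}t_v\le
12b/\delta_0\). In either event \(t_y\le25b/(\delta_0N)\) on \(U_0\). Since
\(|F_y|=f+t_y-z_y\), we obtain
\[
 f^*\le f+\lambda,\qquad\text{where }
 \lambda=\frac{25b}{\delta_0N}+\frac{100\Gamma}{\delta_0}.
\]
Thus \(h_x\ge-\lambda\) for \(x\in X'\), while \(h_x\ge g/3\ge|X|\) for
\(x\in X\setminus X'\). As \(|X|\lambda\le b/8+\beta^2\Gamma N/20\),
inequality \eqref{eq:sum} yields
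\[
 \Pi-\binom N2\ge\frac b8+\sum_{x\in X'}(h_x+\lambda)+R_0-R',
\]
where \(R'\) counts the edges inside \(X'\) with noncore colors. If
\(|X'|<k_1\), then \(R_0=R'\). Otherwise \(R_0=0\), and by \eqref{eq:rich},
\[
 \frac b8+\sum_{x\in X'}(h_x+\lambda)
 \ge\frac{\delta_0N|X'|-|S|}{16}\ge\frac{\delta_0N|X'|}{32}\ge R' .
\]
This proves \eqref{eq:count}.

For \(v\in W\) define its \emph{surplus} by
\[
 s(v)=d_\varphi(v)+|\{c\in S:v\in V_c\}|+2k_v-D,
\]
so that \(|s(v)|=O(\delta_1)N\). Call \(c\in S\) odd if \(|V_c|\) is odd,
and let \(q\) be the number of odd colors. Since all edges meeting \(X\)
are colored, \eqref{eq:count} says that
\begin{equation}\label{eq:surplus}
 \sum_{v\in W}s(v)-q=2\Pi-DN\quad\text{is even and nonnegative.}
\end{equation}

\step{Step 9: Finishing the flat case.}
Here \(s(v)+d_v\) is the number of colors outside \(S_v\) seen by \(v\).
These include the labels of the out-arcs of \(v\) and, in addition to them,
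the colors of the rich edges at \(v\). Each arc lost through an exemption
is made up by a rich edge. So \(s(v)\ge0\), and we think of \(v\) as
holding \(s(v)\) units. Every favored vertex holds a unit, and every rich
edge not used for an exemption supplies a unit.

There is a set of \(\delta_2N\) \emph{special} units with at most
\(1/\delta_0\) at any vertex. Under the first alternative of
\eqref{eq:hard}, take them from the rich edges of a minimal subset of \(X\)
with \(\sum r_x\ge2\delta_2N\). Otherwise take them from the favored
vertices. A unit at \(v\) \emph{fits} \(c\) if \(v\in V_c\). Each unit fits
all but \(2\delta_1N\) core colors, and each core color fits all but
\(5\beta N/\delta_0\) special units.

We match each odd color to a unit that fits it, and split all other units
into pairs lying at distinct vertices. If \(q\le\delta_2N/2\), match the
odd colors to special units greedily. By \eqref{eq:surplus} an even number
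of units remain. There are at least \(\delta_2N/2\) of them, so no vertex
holds more than half, and they can be paired. If \(q>\delta_2N/2\), set
aside half of the special units. For the same reason the others can be
paired, with at most one left over. Add the leftover unit and some of the
pairs to those set aside, to obtain exactly \(q\) units. Among these, any
odd color fits at least \(\delta_2N/4\), and any set of more than
\(2\delta_1N\) odd colors has a member fitting each unit. So Hall's theorem
gives the matching.

Delete from each odd \(V_c\) the vertex of its unit. Then, for each pair in
turn, delete its two vertices from some \(V_c\) that contains both and is
not overloaded. Each \(V_c\) loses \(O(\delta_1)N\) vertices and ends with
even size. Each \(v\in W\) now lies in exactly \(D-d_\varphi(v)\) of these
sets. Apply Lemma~\ref{lem:complete} to the graph of uncolored edges on
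\(W\), with \(Q(e)=S\setminus L(e)\) and with \(\alpha/2\) in place of
\(\alpha\). Its hypotheses on \(Q\) follow from \(\err(e)\le\eta N\) and
the definitions of \(W\), \(S\), and \(S_v\). This completes the coloring.

\step{Step 10: Finishing the split case.}
Here \(k_v=f\pm O(\delta_1)N\). Discard free slots \((v,c)\) with
\(c\in F_v\), as evenly as possible over \(W\), and lower the numbers
\(k_v\) accordingly, until \(\sum s(v)=q\). This is possible by
\eqref{eq:surplus}. Since \(q\le(1-\nu/2)N\), we can delete one vertex from
each odd \(V_c\), using distinct vertices. Now every \(V_c\) has even size
and \(\sum s(v)=0\).

While there are \(u,v\) with \(s(u)>0>s(v)\), choose a path \(uwv\) of
uncolored edges with \(w\) not overloaded. Direct it from \(u\) to \(v\),
set its edges aside, count them in \(d_\varphi\), and lower \(k_u\) and
\(k_w\) by one. This lowers \(s(u)\) by one, raises \(s(v)\) by one, and
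leaves \(s(w)\) unchanged. At the end \(s(v)=0\) for all \(v\), each vertex
meets \(O(\delta_1)N\) edges set aside, and still
\(k_v=f\pm O(\delta_1)N\).

Introduce \(K=2\max k_v+2\lceil\delta_1N\rceil\) artificial colors, allowed
on all edges. We give them sets \(V_c\subseteq W\) of even size so that
each \(v\) lies in exactly \(2k_v\) of them. Each \(v\) must be omitted
from \(K-2k_v\le K/4\) sets. As \(K\) is even, the total number of
omissions is a sum of \(K\) integers of the same parity as \(|W|\), each
within \(2\) of their mean. That mean is at least \(2\) and is
\(O(\delta_1/\nu)N\), so the Gale--Ryser theorem provides the sets. By
Lemma~\ref{lem:complete}, we can color the remaining edges, other than
those set aside, with core and artificial colors.

The artificially colored edges form a graph with degrees \(2k_v\). Give it
an Eulerian orientation and add the arcs set aside. The out-degree \(k\) of
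a vertex \(v\) now equals the number of its free, undiscarded colors in
\(F_v\), and \(k\ge\nu N/4\). It remains to assign these colors to the
out-arcs of \(v\).

Treat the vertices in turn. Join an out-arc \(vw\) to such a color \(c\) if
\(c\in L(vw)\setminus F_w\) and \((w,c)\) is free, and choose a perfect
matching of this bipartite graph uniformly at random. Stop if, for some
\(v\) and \(w\), more than \(\delta N\) arcs entering \(w\) have received
colors of \(F_v\). Until then the bipartite graph has minimum degree at
least \(k-2\eta N\ge0.9k\), since \(\err(vw)\le\eta N\) and
\(p_c(v)\ge1-\eta\). So a perfect matching exists.

A perfect matching containing a given edge can be switched along at least
\(k/2\) four-cycles to avoid that edge, and the switch is determined by its
result. So each edge is chosen with probability at most \(2/k\). Hence an
arc \(uw\) receives a color of \(F_v\) with conditional probability at most
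\(8|F_u\cap F_v|/(\nu N)\). A small color is dense at no more than
\(100\beta N\) vertices, so these bounds sum over \(u\) to
\(O(\beta/\nu)N\le\delta N/2\). By Chernoff's bound and a union bound over
\(v\) and \(w\), with high probability the process never stops. It then
produces a complete coloring.
\end{proof}

\section{List chromatic indices and list Ramsey numbers}
We now combine the two preceding sections.

\medskip
\textbf{Proof of Theorem~\ref{thm:main}.}
Clearly \(\chi'_\ell(K_N)\ge N-1\). Let \(\varepsilon_0\) be the constant
from Lemma~\ref{lem:structured}(i), and put \(\nu=\varepsilon_0/3\). Let
\(\varepsilon\le\nu\) be a constant for which
Lemma~\ref{lem:structured}(ii) holds. Let \(N\) be large and even, and let
\(L\) be an \((N-1)\)-list assignment on \(E(K_N)\).

If \(L\) is not \(\varepsilon\)-structured, apply
Lemma~\ref{lem:unstructured}. If it is \(\varepsilon\)-structured with
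\(|S^*|\le(1-\nu)N\), apply Lemma~\ref{lem:structured}(ii). Otherwise
\eqref{eq:structured} gives
\[
 \sum_{uv}\bigl(|F_u^*|+|F_v^*|\bigr)
 \le\varepsilon N^3+\binom N2(D-|S^*|)\le(\varepsilon+\nu)N^3 .
\]
Replacing every \(F_v^*\) by the empty set leaves an error of at most
\((2\varepsilon+\nu)N^3\le\varepsilon_0N^3\), so
Lemma~\ref{lem:structured}(i) applies. In every case \(L\) has a complete
coloring.\qed

\medskip
\textbf{Proof of Theorem~\ref{thm:ramsey}.}
For \(n=1\) both numbers equal \(2\), and \(n\ge3\) is
Theorem~\ref{thm:ZMZ}. Let \(n=2\). If \(k\) is even, then
\(\chi'_\ell(K_k)\le k\) by \cite{HJ}, so \(r_\ell(K_{1,2};k)\ge k+1\). If
\(k\) is odd and \(k+1\ge N_0\), then \(\chi'_\ell(K_{k+1})=k\) by
Theorem~\ref{thm:main}, so \(r_\ell(K_{1,2};k)\ge k+2\). By
Theorem~\ref{thm:BR}, in both cases the bound equals \(r(K_{1,2};k)\),
which is also an upper bound.\qed

\begin{thebibliography}{99}

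\bibitem{AlonEtAl}
N.~Alon, M.~Buci\'c, T.~Kalvari, E.~Kuperwasser, and T.~Szab\'o,
List Ramsey numbers, \emph{J. Graph Theory} 96 (2021), 109--128.

\bibitem{BKLO}
B.~Barber, D.~K\"uhn, A.~Lo, and D.~Osthus, Edge-decompositions of graphs
with high minimum degree, \emph{Adv. Math.} 288 (2016), 337--385.

\bibitem{BurrRoberts}
S.~A. Burr and J.~A. Roberts, On Ramsey numbers for stars,
\emph{Utilitas Math.} 4 (1973), 217--220.

\bibitem{CP}
C.~J. Casselgren and L.~A. Pham, Restricted extension of sparse partial
edge colorings of complete graphs, \emph{Electron. J. Combin.} 28(2)
(2021), P2.8.

\bibitem{EGJ}
S.~Ehard, S.~Glock, and F.~Joos, Pseudorandom hypergraph matchings,
\emph{Combin. Probab. Comput.} 29 (2020), 868--885.

\bibitem{EG}
P.~Erd\H{o}s and T.~Gallai, On maximal paths and circuits of graphs,
\emph{Acta Math. Acad. Sci. Hungar.} 10 (1959), 337--356.

\bibitem{Galvin}
F.~Galvin, The list chromatic index of a bipartite multigraph,
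\emph{J. Combin. Theory Ser. B} 63 (1995), 153--158.

\bibitem{HJ}
R.~H\"aggkvist and J.~Janssen, New bounds on the list-chromatic index of
the complete graph and other simple graphs, \emph{Combin. Probab. Comput.}
6 (1997), 295--313.

\bibitem{HSS}
A.~J.~W. Hilton, D.~S.~G. Stirling, and T.~Slivnik, A vertex-splitting
lemma, de Werra's theorem, and improper list colourings,
\emph{J. Combin. Theory Ser. B} 72 (1998), 91--103.

\bibitem{Jafari}
A.~Jafari, The List Edge-Coloring Conjecture for new infinite families,
arXiv:2608.22895 (2026).

\bibitem{Kahn}
J.~Kahn, Asymptotically good list-colorings,
\emph{J. Combin. Theory Ser. A} 73 (1996), 1--59.

\bibitem{MD}
N.~S. Mendelsohn and A.~L. Dulmage, Some generalizations of the problem of
distinct representatives, \emph{Canad. J. Math.} 10 (1958), 230--241.

\bibitem{RuotoloSong}
J.~Ruotolo and Z.-X. Song, Multicolor Ramsey number for double stars,
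\emph{Discrete Math.} 347 (2024); arXiv:2211.03642.

\bibitem{Schauz}
U.~Schauz, Proof of the list edge coloring conjecture for complete graphs
of prime degree, \emph{Electron. J. Combin.} 21(3) (2014), P3.43.

\bibitem{ZMZ}
Q.~Zhao, Y.~Mao, and X.~Zhou, Multicolor Ramsey and list Ramsey numbers for
star-like trees, arXiv:2609.06378 (2026).

\end{thebibliography}

\end{document}
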